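\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\R}{\mathbb R}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\supp}{supp}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\1}{\mathbf 1}
\newcommand{\cP}{\mathcal P}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\sg}{\mathsf g}
\newcommand{\sw}{\mathsf w}
\newcommand{\se}{\mathsf e}
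\newcommand{\op}{\mathrm{op}}
\newcommand{\Fr}{\mathrm F}
\allowdisplaybreaks[2]
\title[SK finite-size corrections beyond two-thirds]{Finite-size corrections beyond the two-thirds exponent in the Sherrington--Kirkpatrick model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
We prove that the finite-size bias in the zero-field Sherrington--Kirkpatrick
model is polynomially smaller than $N^{-2/3}$, the order suggested by
simulations and by replica arguments. At every fixed inverse temperature
greater than one, the mean free energy per spin is within
$O(N^{-3/4}\log^4N)$ of the Parisi value. At zero temperature, the bias is
$O(N^{-2/3-\eta})$ for an absolute constant $\eta>0$. It follows that the
exponents $4/15$ and $7/15$ in the ground-state variance bounds of Aronow
and Lopatto can both be improved, and that the six-fifths upper-tail law
holds on a larger range of deviations.
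\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The free energy per spin of the Sherrington--Kirkpatrick (SK) model
\cite{SK} converges to the variational value proposed by Parisi
\cite{Parisi}. The limit exists by the work of Guerra and Toninelli
\cite{GT}, and it was identified by Guerra \cite{Guerra} and Talagrand
\cite{Talagrand}. This paper concerns the speed of convergence at low
temperature and zero external field, and its consequences for the
fluctuations of the ground-state energy.

The bias of the mean is commonly expected to have order $N^{-2/3}$. This
exponent has been fitted to simulations of the ground-state energy by
Boettcher \cite{Boettcher} and Palassini \cite{Palassini}, and to
simulations of the low-temperature free energy by Billoire
\cite{Billoire}. Aspelmeier, Billoire, Marinari, and Moore obtained it by
truncating the replica-symmetry-breaking scheme at a size-dependent depth
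\cite{ABMM}. Franz, Parisi, and Ricci-Tersenghi recently revisited the
question, nonrigorously, through the locking of overlaps in coupled
systems \cite{FPR}.

Rigorous work on fluctuations in this regime includes the
superconcentration theorems of Chatterjee \cite{Chatterjee} and of Chen,
Handschy, and Lerman \cite{CHL}. Polynomial bounds are due to Aronow and
Lopatto \cite{AL}, who combined an optimized Guerra interpolation with the
Brascamp--Lieb inequality \cite{BL} and Lopatto's theorem that the Parisi
measure is supported on an interval \cite{Lopatto}. For every inverse
temperature $\beta>1$, and for the ground state, they placed the bias
between orders $N^{-11/12}$ and $N^{-2/3}$, and the variance between
orders $N^{4/15}$ and $N^{7/15}$. Their upper bound on the bias thus has
exactly the expected order.

Two later developments concern fixed finite $\beta>1$. Preprints of OpenAI
\cite{OAIscale,OAIlaw} show that the variance of the logarithmic partition
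function is asymptotic to a multiple of $N^{1/3}$, and they establish a
limiting law. Pei \cite{Pei} found the constant in the six-fifths law for
upper deviations. The main theorems of these papers give no upper bound on
the bias and do not cover zero temperature. To our knowledge, the upper
bound $N^{-2/3}$ and all four ground-state bounds of \cite{AL} have not
been improved.

We show that the exponent $2/3$ is incorrect, both at fixed low
temperature and for the ground state. The overlap estimate behind the
bound $N^{-2/3}$ uses convexity and gauge symmetry. The additional
information used here is the relation between one spin and the other
$N-1$.

\subsection{Main results}
With independent standard Gaussian couplings $(g_{ij})_{1\le i<j\le N}$,
put
\[
 H_N(\sigma)=\frac1{\sqrt N}\sum_{i<j}g_{ij}\sigma_i\sigma_j,\qquad
 F_{N,\beta}=\log\sum_{\sigma\in\{-1,1\}^N}e^{\beta H_N(\sigma)},\qquad
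 G_N=\max_\sigma H_N(\sigma).
\]
Let $P_\beta=\lim_N\E F_{N,\beta}/N$ and $e_*=\lim_N\E G_N/N$.

\begin{theorem}\label{thm:fixed}
For every fixed $\beta>1$, there is $C_\beta<\infty$ such that, for all
$N\ge2$,
\[
 0\le P_\beta-\frac{\E F_{N,\beta}}N\le C_\beta N^{-3/4}(\log N)^4 .
\]
\end{theorem}
In the other direction, the variance asymptotics of \cite{OAIlaw} and
\cite[Lemma~7.4]{AL} give a lower bound of order $N^{-5/6}$. The bias
exponent, if it exists, therefore lies in $[3/4,5/6]$.

The next result improves each of the four bounds in
\cite[Theorem~1.3]{AL} by a power of $N$.

\begin{theorem}\label{thm:ground}
There are absolute constants $\eta,c,C>0$ such that, for all sufficiently
large $N$,
\[
 \begin{gathered}
 cN^{4/15+2\eta/5}\le\Var G_N\le CN^{7/15-4\eta/5},\\
 cN^{-11/12+\eta/2}\le e_*-\frac{\E G_N}N\le CN^{-2/3-\eta}.
 \end{gathered}
\]
\end{theorem}

The ground-state tail estimate in \cite[Theorem~1.6]{AL} begins at total
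deviations of order $N^{1/3}$. It remains valid below that scale.

\begin{theorem}\label{thm:tail}
With the same $\eta$, there are absolute constants $A,x_*,c,C>0$ such
that, for all sufficiently large $N$ and $AN^{-2/3-\eta}\le x\le x_*$,
\[
 e^{-CNx^{6/5}}\le\Prob\{G_N\ge N(e_*+x)\}\le e^{-cNx^{6/5}}.
\]
\end{theorem}

We do not claim that any of the bias or variance exponents is optimal. The
constant $\eta$ produced by the proof is very small, and we have not
computed it. In particular, we do not prove the predicted order $N^{1/3}$
for $\Var G_N$.

\subsection{Ideas of the proof}
We work with the interpolation of \cite{AL}. It replaces a fraction $r$ of
the interaction by a hierarchical Gaussian field, whose profile is
optimized at finite $N$. The bias is then controlled by the integral over
$r\in[0,1]$ of a mean-square overlap error, and \cite{AL} bounds this error
by roughly $(Nr)^{-2/3}$. The integral of that bound is dominated by $r$ of
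order one. We retain it for small $r$ and improve it elsewhere.

\medskip
\emph{Step 1: A cavity increment with cubic error.}
As in the scheme of Aizenman, Sims, and Starr \cite{ASS}, we compare sizes
$N-1$ and $N$, using a cavity interpolation of Talagrand's type
\cite[Section~1.6]{TalagrandBook}. At the optimized profile, its
derivatives at the two endpoints are opposite to second order in the
overlap error. The trapezoid rule therefore leaves only a third moment,
which is about $(Nr)^{-1}$. Removing the field costs
$N^{-2/3}r^{1/3}$. The two errors balance at $r=N^{-1/4}$, and this gives
Theorem~\ref{thm:fixed}.

\medskip
\emph{Step 2: Magnetization increments at zero temperature.}
The constants in Step~1 grow too quickly with $\beta$ to reach the ground
state. There we start from the fact that the free energy is already known
to be close to the Parisi value. A sum of nonnegative Fenchel gaps must
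then be small. This forces the increment of one magnetization over a short
time window to be nearly proportional to the increment of its cavity
field.

\medskip
\emph{Step 3: Concentration of the Hessian.}
A fraction $r$ of the variance of the cavity field comes directly from the
driving noise, and the rest comes from the other magnetizations. By Step~2
and symmetry among sites, the part of the magnetization increment that is
nonlinear in the noise has at most $1-r$ times its own variance, up to a
small error. It is therefore small when $r$ exceeds a small negative power
of $N$. The self-overlap then grows at a nearly deterministic rate. This
permits Brascamp--Lieb averaging over longer intervals, which gains a power
of $N$.

\medskip
Several ingredients have antecedents. The normalized law, the contact
conditions, and the one-sided comparisons on quantile intervals come from
\cite{AL}. Inequality \eqref{eq:projection} is a form of the covariance
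decay in stochastic localization \cite{Eldan}. Projection estimates of
this kind, and higher-order cavity expansions around optimized profiles,
are used for centered quantities in \cite{OAIscale,OAIlaw}. The duality in
Step~2 is in the spirit of Mourrat's martingale form of the Parisi formula
\cite{Mourrat} and of the generalized TAP free energy \cite{CPS}.

\section{The optimized interpolation and known estimates}\label{sec:setup}

This section fixes the notation and states the results of \cite{AL} that
are used repeatedly. We adopt the zero-temperature scaling of
\cite[Section~7.1]{AL}. Throughout,
\[
 0\le r\le1,\qquad t=1-r,\qquad M=Nr,\qquad L=\log(2+N).
\]

Let $\beta>1$ and $0<\lambda\le1/2$. A \emph{profile} is a function
$\gamma(q)=\lambda+\nu([0,q])$, where $\nu$ is a measure on $[0,1]$ of mass
$\beta-\lambda$. Let $U$ solve
\[
 \partial_qU+\frac r2\bigl(\Delta U+\gamma|\nabla U|^2\bigr)=0,\qquad
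 U(1,x)=\frac1\beta\log\sum_\sigma e^{\beta(\sqrt tH_N(\sigma)+x\cdot\sigma)},
\]
on $[0,1]\times\R^N$. With $\E_g$ the Gaussian expectation over the
couplings, set
\[
 \cF_{N,r}(\gamma)=\frac1{N\lambda}\log\E_ge^{\lambda U(0,0)}
 +\frac{\lambda t}{4N}-\frac r2\int_0^1q\gamma(q)\dd q,\qquad
 V_N(r)=\min_\gamma\cF_{N,r}(\gamma).
\]
The term $\lambda t/(4N)$ has the same effect as adding to $H_N$ an
independent Gaussian constant of variance $1/2$, after which its covariance
is $(\sigma\cdot\sigma')^2/(2N)$.

The functional $\cP=\cF_{N,1}$ does not depend on $N$. It is the scalar
Parisi functional, and it also makes sense for $\lambda=0$. Its minimum is
denoted by $E(\lambda)$, so that $E(0)=P_\beta/\beta$. At the other
endpoint we write
\[
 \psi_N(\lambda)=V_N(0)
 =\frac1{N\lambda}\log\E_ge^{\lambda F_{N,\beta}/\beta}+\frac\lambda{4N},
 \qquad\psi_N(0)=\frac{\E_gF_{N,\beta}}{N\beta}.
\]

A profile determines a probability law as follows. Sample the couplings
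with density proportional to $e^{\lambda U(0,0)}$ relative to their
Gaussian law. Solve
\[
 \dd X_q=r\gamma(q)\nabla U(q,X_q)\dd q+\sqrt r\dd B_q,\qquad X_0=0,
\]
and sample $\sigma$ from the Gibbs weights in $U(1,X_1)$. Expectations of
the quantities below refer to this law, which is invariant under
permutations of the sites. Let $\cG_q$ be generated by the couplings and
$(X_a)_{a\le q}$. Write $U_q,m_q,H_q$ for the value, gradient, and Hessian
of $U(q,\cdot)$ at $X_q$. Then $m_q=\E[\sigma\mid\cG_q]$, and we put
\[
 \begin{gathered}
 C_q=\Cov(\sigma\mid\cG_q),\qquad S_q=\frac{|m_q|^2}N,\qquad S(q)=\E S_q,\\
 \Omega(q)=\int_q^1(S(a)-a)\dd a,\qquad
 Z_q=\frac{\sigma\cdot m_q}N-\frac{S_q+q}2 .
 \end{gathered}
\]
Let $R_q=\sigma^1\cdot\sigma^2/N$ be the overlap of two copies of $\sigma$
that are conditionally independent given $\cG_q$.

For a \emph{level} $x\in(\lambda,\beta)$, let
$Q(x)=\inf\{q:\gamma(q)\ge x\}$. Then $Q(x)\in\supp\nu$,
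$\gamma(Q(x))\ge x$, and $Q$ maps Lebesgue measure to $\nu$. In integrals
with respect to $\dd x$, the letter $q$ always means $Q(x)$. For an
interval $J$ of levels, $\ell(J)$ is the diameter of $Q(J)$.

\begin{proposition}[{\cite[Sections~2, 4.1, 7.1, 7.4, and Appendix~A]{AL}}]
\label{prop:known}
Let $r>0$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item One has $m_0=0$, $H_q\succeq\gamma(q)C_q$, $H_1=\beta C_1$, and
\[
 \dd U_q=\frac r2\gamma|m_q|^2\dd q+\sqrt r\,m_q\cdot\dd B_q,\qquad
 \dd m_q=\sqrt r\,H_q\dd B_q .
\]
The process $H_q+r\int_0^q\gamma H_a^2\dd a$ is a martingale.
\item $\cF_{N,r}(\gamma)$ is nondecreasing in $r$ and convex in $\gamma$.
Its derivative in the direction $\nu'-\nu$ is
$\frac r2\int\Omega\dd(\nu'-\nu)$.
\item Suppose that $\gamma$ is a minimizer. Every $q\in\supp\nu$ minimizes
$\Omega$ and satisfies
\[
 S(q)=q,\qquad\E\Tr H_q^2\le\frac Nr,\qquad
 \frac{\E\Tr C_q^2}{N^2}\le\frac1{M\gamma(q)^2}.
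\]
For every interval of levels $J\subset[u,\beta)$,
\begin{equation}\label{eq:BL}
 \Var\Bigl(\frac1{|J|}\int_JZ_q\dd x\Bigr)\le\frac1{Mu|J|}.
\end{equation}
\item $V_N$ is Lipschitz on $[0,1]$. For almost every $r$ and every
minimizer,
\[
 4V_N'(r)=\cD_N(r):=\int_\lambda^\beta\E(R_q-q)^2\dd x\le CM^{-1/2},
\]
with $C$ absolute. In particular,
$0\le E(\lambda)-V_N(r)\le CN^{-1/2}$.
\item For $q<p\le1$, one has $(H_q)_{ii}\le\gamma(p)+(r(p-q))^{-1/2}$.
With $X_q$ held fixed,
$|\partial_{g_{ij}}m_{q,j}|\le N^{-1/2}(H_q)_{jj}$.
\end{enumerate}
\end{proposition}

We also use the bound
\begin{equation}\label{eq:varU}
 \Var U_q\le N .
\end{equation}
For step profiles, \cite[Section~2.1]{AL} shows that, given $\sigma$, the
underlying Gaussian coordinates have a density whose negative logarithm has
Hessian at least $I$. It also shows that the conditional law of $U_q$ does
not depend on $\sigma$. Since $U_q$ is $\sqrt N$-Lipschitz in these
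coordinates, \eqref{eq:varU} follows from the Brascamp--Lieb inequality.
General profiles are reached by the step approximation in
\cite[Section~2.6]{AL}, under which the functional and the laws above
converge at fixed $N$.

Let $\gamma_*$ minimize $\cP$ with $\lambda=0$, and let $u_*$ and $X^*$ be
the corresponding scalar solution and diffusion (the case $N=r=1$). The
next statement rests on \cite[Theorem~1.1]{Lopatto}.

\begin{proposition}[{\cite[Lemma~7.2 and its proof, Proposition~7.3]{AL}}]
\label{prop:scalar}
Let $\beta\ge\beta_0>1$. The constants below depend only on $\beta_0$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item For some $q_\beta<1$, one has $\E u_{*,x}(q,X_q^*)^2=q$ on
$[0,q_\beta]$ and $\gamma_*=\beta$ on $[q_\beta,1]$. Moreover,
$\int_0^1\gamma_*=1$, and hence $\gamma_*(q)\le(1-q)^{-1}$.
\item On an interval $[0,T_*]$ with $T_*>0$, the function $\gamma_*$ is
$C$-Lipschitz and $cq\le\gamma_*(q)\le Cq$.
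\item $c\lambda^5\le E(\lambda)-E(0)\le C\lambda^5$ for
$0<\lambda\le\lambda_0$.
\item $|\partial_x^ku_*(q,x)|\le C(1-q)^{1-k}$ for $1\le k\le4$.
\end{enumerate}
\end{proposition}

Part (d) is a rescaling of the smoothing estimate in Step~1 of the proof of
\cite[Lemma~7.2]{AL}. That estimate bounds the derivatives at time zero of
any $1$-Lipschitz solution whose profile is at most $2$ on $[0,1/2]$. With
$s=1-q$, it applies to $(a,x)\mapsto s^{-1}u_*(q+s^2a,sx)$, whose profile
is $s\gamma_*(q+s^2a)$.

Finally, $\psi_N$ is convex by a theorem of Chen; see
\cite[Lemma~5.2]{AL}. Since
$\psi_N(2\lambda)\le E(2\lambda)\le E(0)+C\lambda^5$ for
$2\lambda\le\lambda_0$, this gives
\begin{equation}\label{eq:untilt}
 0\le E(0)-\psi_N(0)\le2\bigl(E(0)-\psi_N(\lambda)\bigr)+C\lambda^5 .
\end{equation}

\section{Overlap estimates on quantile intervals}\label{sec:cells}

We need two refinements of the interval estimate in \cite[Section~3]{AL}.
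One controls overlap errors larger than the diameter of the interval, and
it will give a third moment. The other records the gain when the
self-overlap grows regularly. In this section $r>0$,
$\lambda\ge1/N$, $\beta\le N$, the profile $\gamma$ is a minimizer, and
constants are absolute.

For $q\le p$, put
\[
 \xi_{q,p}=\frac{(\sigma-m_p)\cdot(m_p-m_q)}N,\qquad
 D_{q,p}=\frac{|m_p-m_q|^2}N .
\]
Expanding the definitions gives
\begin{gather}
 Z_p-Z_q=\xi_{q,p}+\tfrac12\bigl(D_{q,p}-(p-q)\bigr),\label{eq:Zinc}\\
 R_q-q=Z_q^1+Z_q^2+\frac{(\sigma^1-m_q)\cdot(\sigma^2-m_q)}N,\qquad
 S_q-q=2\E[Z_q\mid\cG_q],\label{eq:RZ}
\end{gather}
where $Z_q^i$ is computed with $\sigma^i$.

\begin{lemma}\label{lem:residual}
If $a<p$ and $v\in\R^N$ is $\cG_a$-measurable, then
\begin{equation}\label{eq:projection}
 \E[v^TC_pv\mid\cG_a]\le\frac{|v|^2}{r\gamma(a)\gamma(p)(p-a)}.
\end{equation}
If $q\le p$ and $p\in\supp\nu$, then
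$\E\xi_{q,p}^2\le CL^2/(M\gamma(q)^2)$.
\end{lemma}

\begin{proof}
By Proposition~\ref{prop:known}(a) and Cauchy--Schwarz,
$f(p)=\E[v^TH_pv\mid\cG_a]$ satisfies $f'\le-r\gamma(a)f^2/|v|^2$.
Integrating and using $C_p\preceq H_p/\gamma(p)$ proves
\eqref{eq:projection}.

Let $p\in\supp\nu$. We claim that $S(p)-S(p-h)\le2h$ for $0<h\le p$. Since
$S(p)=p$, this is clear if $2h>p$. Otherwise $\Omega(p-2h)\ge\Omega(p)$
gives $\int_{p-2h}^p(p-S(a))\dd a\le2h^2$, and the claim follows because
$S$ is nondecreasing.

Let $a_k=p-2^{-k}(p-q)$ and $k_0=\lceil3\log_2N\rceil$. Write $m_p-m_q$ as
the sum of the vectors $v_k=m_{a_{k+1}}-m_{a_k}$, $0\le k<k_0$, and
$v_{k_0}=m_p-m_{a_{k_0}}$. The claim gives
$\E|v_k|^2\le4N(p-a_{k+1})$. For $k<k_0$, inequality
\eqref{eq:projection} yields
\[
 N^{-2}\E\bigl((\sigma-m_p)\cdot v_k\bigr)^2\le\frac4{M\gamma(q)^2}.
\]
The same bound holds for $k=k_0$, because $C_p\preceq NI$ and
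$M\gamma(q)^2\le N^3$. The triangle inequality in $L^2$ completes the
proof.
\end{proof}

\begin{lemma}\label{lem:cell}
Let $J\subset[u,\beta)$ be an interval of levels with $|J|\le u$ and
$\ell(J)\le s$. Then
\begin{equation}\label{eq:celltail}
 \int_J\E(|Z_q|-s)_+^2\dd x+\int_J\E(|R_q-q|-2s)_+^2\dd x\le\frac{CL^2}{Mu},
\end{equation}
and
\begin{equation}\label{eq:cellgain}
 \int_J\E(R_q-q)^2\dd x\le\frac{CL^2}{Mu}
 +Cs|J|\sup_{\substack{a,p\in Q(J)\\a\le p}}\E|D_{a,p}-(p-a)| .
\end{equation}
\end{lemma}

\begin{proof}
A point $x\in J$ divides $J$ into a left part $J_-$ and a right part $J_+$.
Let $\overline Z_\pm$ be the average of $Z_{Q(x')}$ over $x'\in J_\pm$. Let
$\overline\xi_\pm$ be the corresponding average of $|\xi|$, taken between
the times $Q(x)$ and $Q(x')$. Since $D\ge0$, identity \eqref{eq:Zinc} gives
\[
 \overline Z_--\overline\xi_--s/2\le Z_{Q(x)}\le
 \overline Z_++\overline\xi_++s/2 .
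\]
The averages $\overline Z_\pm$ are centered by
Proposition~\ref{prop:known}(c), and $|Z_q|\le2$. By \eqref{eq:BL} and
Lemma~\ref{lem:residual},
\[
 \E(|Z_{Q(x)}|-s)_+^2\le C\sum_\pm\min\Bigl\{1,\frac1{Mu|J_\pm|}\Bigr\}
 +\frac{CL^2}{Mu^2}.
\]
Integration over $J$ bounds the first term of \eqref{eq:celltail}. The
bound on the second follows from \eqref{eq:RZ}, in which the bilinear term
has second moment $\E\Tr C_q^2/N^2\le1/(Mu^2)$.

Next average \eqref{eq:Zinc} over all $x'\in J$. This gives
$|Z_{Q(x)}|\le|\overline Z|+\overline\xi+\overline D$, where $\overline D$
is an average of variables $|D_{a,p}-(p-a)|$ with $a,p\in Q(J)$. Hence
\[
 \min\{|Z_{Q(x)}|,s\}^2\le3\overline Z^2+3\overline\xi^2+3s\overline D .
\]
Take expectations, integrate over $J$, and combine the result with
\eqref{eq:celltail} and \eqref{eq:RZ} to obtain \eqref{eq:cellgain}.
\end{proof}

\begin{corollary}\label{cor:shell}
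If $I\subset[u,2u]$ is an interval of levels and $s>0$, then
\begin{align}
 \int_I\E(|R_q-q|-2s)_+^2\dd x
 &\le\frac{CL^2}{Mu}\Bigl(1+\frac{\ell(I)}s\Bigr),\label{eq:shelltail}\\
 \int_I\E(R_q-q)^2\dd x
 &\le CL^2\Bigl(\frac1{Mu}+M^{-2/3}u^{-1/3}\ell(I)^{2/3}\Bigr).
 \label{eq:shell}
\end{align}
\end{corollary}

\begin{proof}
Divide $I$ into at most $1+\ell(I)/s$ intervals $J$ with $\ell(J)\le s$,
and apply \eqref{eq:celltail}. For \eqref{eq:shell}, use
$z^2\le8s^2+2(|z|-2s)_+^2$ with $s^3=\ell(I)/(Mu^2)$, letting
$s\downarrow0$ if $\ell(I)=0$.
\end{proof}

Below, \emph{dyadic levels} are the numbers $u=2^j\lambda<\beta$ with
$j\ge0$. There are at most $CL$ of them.

\section{The cavity increment at fixed temperature}\label{sec:fixed}

In this section $\beta>1$ is fixed, and constants may depend on it. We
first compare consecutive system sizes, with an error given by the third
moment
\[
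 T(\gamma)=\int_\lambda^\beta\E|R_q-q|^3\dd x .
\]
We then bound $T(\gamma)$ in terms of the scalar excess
$\varepsilon(\gamma)=\cP(\gamma)-E(0)\ge0$. The excess enters the
comparison with a favorable sign, so it can be absorbed.

\subsection{Cancellation of the quadratic term}

\begin{proposition}\label{prop:cavity}
If $N\ge2$, $r>0$, and $\gamma$ minimizes $\cF_{N,r}$, then
\[
 \bigl|N\cF_{N,r}(\gamma)-(N-1)\cF_{N-1,r}(\gamma)-\cP(\gamma)\bigr|
 \le C\bigl(T(\gamma)+N^{-1}\bigr).
\]
\end{proposition}

\begin{proof}
Approximate $\nu$ by measures $\sum_{j=1}^k(x_j-x_{j-1})\delta_{q_j}$, with
$\lambda=x_0<\dots<x_k=\beta$ and $0\le q_1<\dots<q_k=1$. At fixed $N$, the
three functionals and $T$ converge. By Proposition~\ref{prop:known}(c),
$\int|S(q)-q|\,\nu(\dd q)\to0$. We work with such a step profile and write
$o(1)$ for errors that vanish along the approximation.

\medskip
\emph{Step 1: Interpolation on a cascade.}
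Let $(w_\alpha)_{\alpha\in\mathbb N^k}$ be a Ruelle cascade with parameters
$x_0/\beta,\dots,x_{k-1}/\beta$. For two states $(\alpha^1,\sigma^1)$ and
$(\alpha^2,\sigma^2)$, let $j$ be the number of generations shared by
$\alpha^1$ and $\alpha^2$, and put $q=q_j$ if $j\ge1$. Let $R$ and $R_-$ be
the normalized overlaps of all $N$ spins and of the first $N-1$ spins. Take
independent centered Gaussian fields $\mathcal H_0,\mathcal H_1$ whose
covariances vanish for $j=0$ and, for $j\ge1$, are respectively
\[
 (N-1)\Bigl(\frac t2R_-^2+rqR_-\Bigr)+q\sigma_N^1\sigma_N^2
 \qquad\text{and}\qquad
 N\Bigl(\frac t2R^2+rqR\Bigr)+\frac t2q^2 .
\]
For $0\le\theta\le1$, define
\[
 \phi(\theta)=\frac1\beta\E\log\sum_{\alpha,\sigma}w_\alpha
 \exp\bigl\{\beta(\sqrt\theta\,\mathcal H_1+\sqrt{1-\theta}\,\mathcal H_0)\bigr\},
\]
and let $[\,\cdot\,]_\theta$ be the expected Gibbs average over replicas.

We use two standard properties of cascades; see
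\cite[Sections~14.2--14.3]{TalagrandBook}. First, the free energy is given
by the backward recursion with parameters $x_j$. Second, the law of $j$
under $[\,\cdot\,]_\theta$ does not depend on $\theta$ and gives mass
$(x_j-x_{j-1})/\beta$ to each $j\ge1$. Given $j$, the two spin
configurations come from copies of the tilted process that share exactly
$j$ generations and are conditionally independent afterwards. The
spin-independent field with covariance $tq^2/2$ contributes
$\frac t2\int q\gamma$ to $\phi(1)$, so
\[
 \phi(1)-\phi(0)=N\cF_{N,r}(\gamma)-(N-1)\cF_{N-1,r}(\gamma)-\cP(\gamma).
\]
Given $j\ge1$, the overlap $R$ has the law of $R_q$ when $\theta=1$, and
$R_-$ is independent of $\sigma_N^1\sigma_N^2$ when $\theta=0$.

Put $y=\1_{\{j\ge1\}}(R-q)$ and
$z=\1_{\{j\ge1\}}(\sigma_N^1\sigma_N^2-q)$. The difference of the two
covariances is
\[
 \Theta=t\Bigl(yz-\frac{y^2}2-\frac{(y-z)^2}{2(N-1)}\Bigr).
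\]
It is bounded and vanishes when the two states coincide. Gaussian
integration by parts gives $\phi'(\theta)=-\frac\beta2[\Theta]_\theta$ and,
for a bounded function $f$ of $n$ replicas,
\begin{equation}\label{eq:replica}
 \frac{\mathrm d}{\mathrm d\theta}[f]_\theta
 =\beta^2\Bigl[f\Bigl(\sum_{l<l'\le n}\Theta_{ll'}
 -n\sum_{l\le n}\Theta_{l,n+1}
 +\frac{n(n+1)}2\Theta_{n+1,n+2}\Bigr)\Bigr]_\theta .
\end{equation}

\medskip
\emph{Step 2: Derivative bounds.}
By \eqref{eq:replica} and Gronwall's inequality, $[f]_\theta\le C[f]_1$ for
nonnegative functions of two replicas. Let $\|\cdot\|_p$ denote norms at
$\theta=1$, and set $\delta=\|y\|_3+N^{-1}$. Then
$\delta^3\le C(T(\gamma)+N^{-1})$ and $\|\Theta\|_3\le C\delta$. H\"older's
inequality in \eqref{eq:replica} gives
\begin{equation}\label{eq:move}
 |[f]_1-[f]_0|\le C\delta\|f\|_{3/2}
\end{equation}
for functions of two replicas. Applying \eqref{eq:replica} twice gives
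$|\phi'''|\le C\delta^3$. By the trapezoid rule,
\begin{equation}\label{eq:trapezoid}
 \phi(1)-\phi(0)=-\frac\beta4\bigl([\Theta]_0+[\Theta]_1\bigr)+O(\delta^3).
\end{equation}

\medskip
\emph{Step 3: The two endpoints.}
Symmetry among sites gives $[yz]_1=[y^2]_1$. Therefore
\[
 [\Theta]_0+[\Theta]_1
 =t[yz]_0+\frac t2\bigl([y^2]_1-[y^2]_0\bigr)+O(N^{-1}).
\]
The middle term is $O(\delta^3)$ by \eqref{eq:move}. Let $\bar z$ be the
conditional mean of $z$ given $j$ at $\theta=0$. For a bounded function $f$
of $j$, symmetry gives $[fz]_1=[fy]_1=o(1)$. Hence, by \eqref{eq:move},
\[
 \|\bar z\|_3^3=\bigl[\bar z|\bar z|z\bigr]_0
 \le C\delta\|\bar z\|_3^2+o(1),
\]
so $\|\bar z\|_3\le C\delta+o(1)$. Conditional independence at $\theta=0$
and $|R-R_-|\le2/N$ give $[yz]_0=[y\bar z]_0+O(N^{-1})$. Since
$[y\bar z]_1=o(1)$, another use of \eqref{eq:move} yields
\[
 |[y\bar z]_0|\le C\delta\|y\|_3\|\bar z\|_3+o(1)\le C\delta^3+o(1).
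\]
Inserting these bounds into \eqref{eq:trapezoid} proves the proposition.
\end{proof}

\subsection{The third moment}
The estimates of Section~\ref{sec:cells} weaken at small levels. A small
scalar excess compensates for this by keeping the corresponding overlaps
small.

\begin{lemma}\label{lem:local}
There is $A=A(\beta)\ge1$ such that every profile satisfies, with
$\omega=\lambda+\varepsilon(\gamma)^{1/5}$,
\[
 \gamma(q)\le A(q+\omega)\quad(0\le q\le1),\qquad
 Q(x)\le A(x+\omega)\quad(\lambda<x<\beta).
\]
\end{lemma}

\begin{proof}
We adapt the proof of \cite[Proposition~7.3]{AL}. Put $v=\gamma-\gamma_*$
and $f(\theta)=\cP(\gamma_*+\theta v)$. The scalar case of
\cite[Proposition~A.1 and Lemmas~A.2--A.3]{AL}, together with
$u_{xx}\le\beta$, provides functions $\zeta_\theta\ge c>0$ such that
\[
 \Bigl(\int_0^1v\zeta_\theta\varphi\dd q\Bigr)^2
 \le Cf''(\theta)\bigl(\|\varphi'\|_{L^2}^2+\|\varphi\|_\infty^2\bigr)
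\]
for every Lipschitz $\varphi$ with compact support in $(0,1)$.

Let $q\le T_*/2$ and $a=|v(q)|>0$. We use the monotonicity of $\gamma$ and
Proposition~\ref{prop:scalar}(b). If $v(q)>0$, then $v\ge a/2$ on
$[q,q+ca]$. If $v(q)<0$, then $a\le Cq$ and $v\le-a/2$ on $[q-ca,q]$. For
small $c$, the relevant interval lies in $[0,T_*]$. A tent function of
height one on its middle half gives $f''(\theta)\ge ca^5$. Since
$f'(0)\ge0$, we obtain $\varepsilon(\gamma)\ge ca^5$.

Thus $cq-C\omega\le\gamma(q)\le C(q+\omega)$ on $[0,T_*/2]$. As $\gamma$ is
nondecreasing and at most $\beta$, these bounds extend to $[0,1]$ with
other constants. The lemma follows.
\end{proof}

\begin{lemma}\label{lem:third}
Let $N\ge\beta$, $\lambda\ge1/N$, and $r>0$. If $\gamma$ minimizes
$\cF_{N,r}$, then
\[
 T(\gamma)\le\frac{CL^3}M\Bigl(L+\frac{\varepsilon(\gamma)^{1/5}}\lambda\Bigr).
\]
\end{lemma}

\begin{proof}
Let $\Psi(s)=\int_\lambda^\beta\E(|R_q-q|-s)_+^2\dd x$. This function is
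bounded and nonincreasing, and $T(\gamma)=3\int_0^2\Psi(s)\dd s$. The range
$s\le1/N$ contributes at most $C/N$. It therefore suffices to find
constants $s_0,C_1>0$ such that
\begin{equation}\label{eq:weak}
 \Psi(C_1s)\le\frac{CL^2}{Ms}\Bigl(L+\frac\omega\lambda\Bigr),
 \qquad0<s\le s_0 .
\end{equation}
Take $C_1\ge2$. By \eqref{eq:shelltail} and Lemma~\ref{lem:local}, the
levels in $[u,2u]$ contribute at most
\[
 \frac{CL^2}{Ms}\Bigl(\frac su+1+\frac\omega u\Bigr).
\]
If $s\le\omega$, summation over dyadic levels proves \eqref{eq:weak}. If
$s>\omega$, it bounds the contribution of the levels $x\ge s$.

It remains to treat $x<s$ when $s>\omega$. Then $q=Q(x)\le2As$. Put
$u=A(4A+1)s$ and $s'=3Au$, and choose $s_0$ so that $2u<\beta$. By
Lemma~\ref{lem:local}, every $p\in Q([u,2u])$ satisfies $4As\le p\le s'$
and $\gamma(p)\ge s$. By \eqref{eq:celltail} and \eqref{eq:RZ}, one such
$p$ also satisfies
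\begin{equation}\label{eq:Sp}
 \E(S_p-3s')_+^2\le4\E(|Z_p|-s')_+^2\le\frac{CL^2}{Ms^2}.
\end{equation}

Run two conditionally independent copies of the process from time $q$. Then
\[
 R_q=\frac{m_p^1\cdot m_p^2}N+\frac{\sigma^1\cdot(\sigma^2-m_p^2)}N
 +\frac{(\sigma^1-m_p^1)\cdot m_p^2}N .
\]
The first term has modulus at most $\max\{S_p^1,S_p^2\}$. Each of the
others has second moment at most
\[
 \frac1{N^2}\E\Tr\bigl(C_p(C_q+m_qm_q^T)\bigr)
 \le\frac1{M\gamma(p)\gamma(q)}\Bigl(1+\frac q{p-q}\Bigr)\le\frac2{Msx}.
\]
For the term containing $C_q$, we used
$\E[C_p\mid\cG_q]\preceq H_q/\gamma(p)$, $C_q\preceq H_q/\gamma(q)$, and
Proposition~\ref{prop:known}(c). For the term containing $m_q$, we used
\eqref{eq:projection} and $S(q)=q$. Define $C_1$ by $C_1s=3s'+2As$. With
\eqref{eq:Sp}, we obtain
\[
 \E(|R_q-q|-C_1s)_+^2\le\frac{CL^2}{Ms^2}+\frac C{Msx}.
\]
The integral over $\lambda<x<s$ is at most $CL^2/(Ms)$, which proves
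\eqref{eq:weak}.
\end{proof}

\subsection{Summation over system sizes}

\begin{proof}[Proof of Theorem~\ref{thm:fixed}]
Let $\Delta_n=n(E(0)-\psi_n(0))\ge0$. This sequence is subadditive by the
Guerra--Toninelli inequality \cite{GT}, and $\Delta_n\le Cn^{1/3}$ by
\cite[Theorem~1.4]{AL}. For large $N$, set
\[
 \lambda=N^{-3/20},\qquad r_0=N^{-1/4},\qquad n_0=\lfloor N/1000\rfloor .
\]
We use this same $\lambda$ for all sizes $n_0\le n\le N$.

\medskip
\emph{Step 1: The system with an auxiliary field.}
Fix $0<r\le r_0$. Choose a minimizer $\gamma_n$ of $\cF_{n,r}$, and let
$\varepsilon_n=\varepsilon(\gamma_n)$. Use $\gamma_n$ as a trial profile at
size $n-1$. Proposition~\ref{prop:cavity}, Lemma~\ref{lem:third}, and
Young's inequality give, for $n_0<n\le N$,
\begin{equation}\label{eq:increment}
 \begin{aligned}
 nV_n(r)-(n-1)V_{n-1}(r)
 &\ge E(0)+\varepsilon_n-\frac{CL^4}{Nr}
   -\frac{CL^3}{Nr\lambda}\varepsilon_n^{1/5}\\
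 &\ge E(0)+\frac{\varepsilon_n}2-CL^4N^{-3/4}(r_0/r)^{5/4}.
 \end{aligned}
\end{equation}
Here we used $(Nr_0)^{-1}=(Nr_0\lambda)^{-5/4}=N^{-3/4}$. By monotonicity
in $r$ and Jensen's inequality,
$n_0V_{n_0}(r)\ge n_0E(0)-\Delta_{n_0}$. Summing \eqref{eq:increment} at
$r=r_0$ therefore gives
\begin{equation}\label{eq:withfield}
 n\bigl(E(0)-V_n(r_0)\bigr)\le\Delta_{n_0}+CL^4N^{1/4},
 \qquad n_0\le n\le N .
\end{equation}
Summing at general $r$, and using $V_N(r)\le E(0)+C\lambda^5$ and
$\Delta_{n_0}\le CN^{1/3}$, gives
\begin{equation}\label{eq:meanexcess}
 \frac1N\sum_{n_0<n\le N}\varepsilon_n\le CN^{-2/3}(r_0/r)^{5/4}.
\end{equation}

\medskip
\emph{Step 2: Removing the field.}
Sum \eqref{eq:shell} over dyadic levels and use Lemma~\ref{lem:local}. For
almost every $r\le r_0$,
\[
 \cD_n(r)\le CL^2\Bigl(\frac1{Nr\lambda}
 +(Nr)^{-2/3}\bigl(1+\lambda^{-1/3}\varepsilon_n^{2/15}\bigr)\Bigr).
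\]
Write $\operatorname{Av}$ for the average over the integers
$n\in[N/3,2N/3]$. By \eqref{eq:meanexcess} and Jensen's inequality,
\[
 \lambda^{-1/3}\operatorname{Av}\varepsilon_n^{2/15}
 \le CN^{1/20-4/45}(r_0/r)^{1/6}\le C(r_0/r)^{1/6}.
\]
For $r\le1/N$ we use $\cD_n(r)\le4\beta$ instead. Integration in $r$ yields
\begin{equation}\label{eq:removefield}
 \operatorname{Av}\bigl(V_n(r_0)-\psi_n(\lambda)\bigr)
 \le\frac{CL^3}{N\lambda}+CL^2N^{-2/3}r_0^{1/3}\le CL^2N^{-3/4}.
\end{equation}

\medskip
\emph{Step 3: A recursion for the bias.}
Subadditivity gives $\Delta_N\le2\operatorname{Av}\Delta_n$. Combining
\eqref{eq:untilt}, \eqref{eq:withfield}, and \eqref{eq:removefield}, we
find
\[
 \Delta_N\le4\Delta_{\lfloor N/1000\rfloor}+CL^4N^{1/4}.
\]
Since $4\cdot1000^{-1/4}<1$, induction gives $\Delta_N\le CL^4N^{1/4}$.
Multiplication by $\beta/N$ proves the theorem.
\end{proof}

\section{Concentration of the Hessian near zero temperature}
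\label{sec:hessian}

For the rest of the paper, $N$ is large, constants are absolute, and
$\beta=N$. We apply Proposition~\ref{prop:scalar} with $\beta_0=2$. Until
the final proof, we also assume
\begin{equation}\label{eq:range}
 N^{-1/7}\le\lambda\le N^{-1/10}.
\end{equation}
This section shows that the quadratic variation of $m$ accumulates at an
almost constant rate and is not carried by any single direction. We write
$\|\cdot\|_\Fr$ and $\|\cdot\|_\op$ for the Frobenius and operator norms.

\begin{proposition}\label{prop:hessian}
There is an absolute constant $\alpha\in(0,1/1000)$ with the following
property. If $\delta=N^{-\alpha}$, $r\ge\delta$, and $\gamma$ minimizes
$\cF_{N,r}$, then
\begin{equation}\label{eq:hessian}
 \int_0^{1-\delta}\E\Bigl(\Bigl|\frac rN\|H_q\|_\Fr^2-1\Bigr|
 +\frac rN\|H_q\|_\op^2\Bigr)\dd q\le C\delta .
\end{equation}
\end{proposition}

We fix such $r$ and $\gamma$, and use two further scales,
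\[
 \kappa=\delta^6,\qquad h=N^{-1/1000}.
\]
The exponent $\alpha$ is chosen at the end of the proof. Until then we
assume only that $h\le\kappa/2$, and no constant depends on $\alpha$.

\subsection{An energy bound and coarse concentration}
Put $b(q)=\E\Tr H_q/N$. Let $\bar U$ solve the same equation as $U$, with
the same profile, after the last spin and all terms containing it are
deleted from the terminal sum. Let $\bar m_q=\nabla\bar U(q,X_q)\in\R^N$.
Its last coordinate is zero. As a function of the couplings and $X_q$, it
does not involve $(g_{iN})_{i<N}$ or $X_{q,N}$.

Consider the reference law under which the couplings are standard Gaussian
and $X/\sqrt r$ is an independent Brownian motion. By Girsanov's theorem,
our law on $\cG_p$ has density proportional to $e^{\Lambda_p}$ relative to
it, where
\begin{equation}\label{eq:density}
 \Lambda_p=\lambda U_0+\int_0^p\gamma(a)\dd U_a
 =\gamma(p)U_p-\int_{[0,p]}U_a\,\nu(\dd a).
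\end{equation}
With $X_a$ held fixed,
$\partial_{g_{ij}}U_a=\sqrt{t/N}\,\E[\sigma_i\sigma_j\mid\cG_a]$.

\begin{lemma}\label{lem:energy}
The function $b$ is nonincreasing, $b\le2r^{-1/2}$, and
$(1-q)\gamma(q)\le2r^{-1/2}$. Moreover,
\[
 E(0)\le\int_0^1b(q)\dd q+3\lambda,\qquad
 r\,\E\int_0^1\gamma(q)|m_q-\bar m_q|^2\dd q\le Cr^{-1/2}.
\]
\end{lemma}

\begin{proof}
Proposition~\ref{prop:known}(a) gives $b'=-\gamma S'$ and
$b(1)=\beta(1-S(1))$. Since $S(a)=a$ on $\supp\nu$, it follows that
\begin{equation}\label{eq:b}
 b(q)+\gamma(q)S(q)=\beta-\int_{(q,1]}a\,\nu(\dd a).
\end{equation}
In particular, $b(0)=\int_0^1\gamma$. At $a=\min\supp\nu$ we have
$b(a)^2\le\E\Tr H_a^2/N\le1/r$ and $b(0)\le b(a)+\lambda$. This proves the
first sentence of the lemma.

Let $I=\int_0^1q\gamma\dd q$, so that $2I=\beta-\int q^2\,\nu(\dd q)$. By
It\^o's formula and \eqref{eq:b},
\[
 \frac1N\E[X_1\cdot\sigma]=r\int_0^1(b+\gamma S)\dd q=2rI .
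\]
Multiply the density $e^{\Lambda_1}$ by the Gibbs weight of $\sigma$, and
integrate by parts in the couplings. This gives
\[
 \frac{\sqrt t}N\E H_N(\sigma)
 =\frac t2\Bigl(\beta-\int\E R_q^2\,\nu(\dd q)\Bigr)-\frac{t\lambda}{2N}
 \le tI .
\]
The Gibbs entropy is at most $N\log2$, so $\E U_1\le N(t+2r)I+\log2$.
Nonnegativity of relative entropy gives
$\lambda^{-1}\log\E_ge^{\lambda U_0}\le\E U_0$. Put
$\iota=\int_0^1\gamma(q)(S(q)-q)\dd q$, and note that
$\int_0^1b=I-\iota$. The drift of $U_q$ now yields
\[
 V_N(r)\le(t+2r)I-\frac r2(I+\iota)-\frac r2I+\frac1N
 =\int_0^1b\dd q+\Bigl(1-\frac r2\Bigr)\iota+\frac1N .
\]
We have $\iota=\lambda\Omega(0)+\int\Omega\dd\nu\le\lambda$, because
$\Omega\le\Omega(1)=0$ on $\supp\nu$. As $E(0)\le V_N(r)+CN^{-1/2}$, the
bound on $E(0)$ follows.

Finally, $Y_q=U_q-\bar U(q,X_q)$ has drift
$\frac r2\gamma|m_q-\bar m_q|^2$, and $Y_0\ge0$ by comparison of the
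terminal conditions. By the Gibbs variational principle, $Y_1$ is at most
$(\log2)/\beta$ plus the Gibbs average of the terms in
$\sqrt tH_N(\sigma)+X_1\cdot\sigma$ that contain $\sigma_N$. By symmetry,
these terms have mean at most $2tI+2rI\le2b(0)$. This proves the last
assertion.
\end{proof}

The measure $\nu$ may have gaps, whereas we need concentration of $S_q$ at
every time. A weak rate is enough.

\begin{lemma}\label{lem:coarse}
For every $q\in[0,1]$, one has $\E|S_q-q|\le h^{40}$.
\end{lemma}

\begin{proof}
\emph{Step 1: The mean.}
Fix $0<p\le1-2/N$, so that $\gamma_*(p)\le\beta/2$. Consider the profile
\[
 \gamma'=\min\{\beta,\gamma_*+\lambda+\lambda\1_{[p,1]}\}.
\]
Its measure $\nu'$ has an atom of mass at least $\lambda$ at $p$. The
difference $v=\gamma'-\gamma_*$ takes values in $[0,2\lambda]$ and vanishes
on $[q_\beta,1]$. Let $u_*+w$ be the scalar solution for $\gamma'$. By
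comparison, $0\le w(q,x)\le\lambda(1-q)$. The drift of $w(q,X_q^*)$ is
$-\frac12\{v(u_{*,x}+w_x)^2+\gamma_*w_x^2\}\le0$. It\^o's formula for $w^2$
therefore gives $\E\int_q^1w_x^2\le2\lambda^2(1-q)^2$. Hence
$\E\int_0^1\gamma'w_x^2\le2\lambda^2\int_0^1\gamma'\le C\lambda^2$. The
term linear in $v$ vanishes by Proposition~\ref{prop:scalar}(a), so
\[
 \cP(\gamma')-E(0)
 =\frac12\E\int_0^1\bigl(2vu_{*,x}w_x+\gamma'w_x^2\bigr)\dd q
 \le C\lambda^2 .
\]
Proposition~\ref{prop:known}(b)--(d) now gives
\[
 \frac{r\lambda}2\bigl(\Omega(p)-\min\Omega\bigr)
 \le\cF_{N,r}(\gamma')-V_N(r)\le C\lambda^2+CN^{-1/2}\le C\lambda^2 .
\]
As $\Omega$ is $1$-Lipschitz, its oscillation on $[0,1]$ is at most
$C\lambda/r$. If $|S(q)-q|=a$, monotonicity of $S$ shows that $\Omega$
changes by at least $a^2/2$ between $q$ and $S(q)$. Thus
$|S(q)-q|\le C\sqrt{\lambda/r}\le Ch^{49}$.

\medskip
\emph{Step 2: The fluctuation.}
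We bound $\E|S_q-S(q)|=2\E(S_q-S(q))_+$. Let $p=q+h^{49}$. If $p>1$, then
$S_q\le1$ and Step~1 give the bound $Ch^{49}$. Otherwise let $\overline S$
be the average of $S_a$ over $[q,p]$ with weight $\gamma(a)$. The equation
for $\dd U_a$ and \eqref{eq:varU} give
\[
 (\Var\overline S)^{1/2}\le\frac C{\sqrt N\,r\lambda(p-q)}\le Ch^{49}.
\]
Since $(S_a)$ is a submartingale, $S_q\le\E[\overline S\mid\cG_q]$ and
$\E\overline S\le S(p)$. Hence
$\E(S_q-S(q))_+\le S(p)-S(q)+Ch^{49}\le Ch^{49}$.
\end{proof}

\subsection{The cavity field on a short window}
We call a number \emph{negligible} if its modulus is at most
$C\kappa^{-C}h^c$ for absolute constants $c,C>0$, and we write $a\simeq a'$
if $a-a'$ is negligible. A random variable $Y$ is \emph{tame} if
$\|Y\|_8\le C\kappa^{-C}$, and \emph{small} if $\E\min\{1,|Y|\}$ is
negligible. By H\"older's inequality, the product of a tame variable and a
small one is small. A variable that is both tame and small has negligible
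$L^4$ norm. All estimates below are uniform over the windows.

Proposition~\ref{prop:known}(a) gives
$\int_0^1\E\|C_q\|_\Fr^2\dd q\le N/(r\lambda^2)$. Together with
Lemma~\ref{lem:energy}, this shows that the integral over $[0,1]$ of the
left side of \eqref{eq:grid} below is at most $N^{-2/3}$. By averaging, we
can choose $q_0\in[0,h)$ so that every point $q=q_j=q_0+jh\le1$ satisfies
\begin{equation}\label{eq:grid}
 N^{-2}\E\|C_q\|_\Fr^2+N^{-1}\E|m_q-\bar m_q|^2\le h^{600}.
\end{equation}
Let $q_n$ be the last grid point in $[0,1-\kappa]$. Fix a window
$[q,p]=[q_j,q_{j+1}]$ with $j<n$, and put
\[
 d=\frac{m_p-m_q}{\sqrt{Nh}},\qquad
 \bar d=\frac{\bar m_p-\bar m_q}{\sqrt{Nh}},\qquad
 \mu_a=m_{a,N},\qquad\hat\mu=\frac{\mu_p-\mu_q}{\sqrt h}.
\]
We have $\E[dd^T\mid\cG_q]\preceq C_q/(Nh)$ and
$h|d|^2=S_p-S_q-2m_q\cdot(m_p-m_q)/N$. Lemma~\ref{lem:coarse} and
\eqref{eq:grid} thus give $\E\bigl||d|^2-1\bigr|\le Ch^{39}$. Interpolating
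with the deterministic bounds $|d|^2,|\bar d|^2\le4/h$ and
$\|C_q\|_\op\le N$, we obtain
\begin{equation}\label{eq:window}
 \bigl\||d|^2-1\bigr\|_{16}+\|d-\bar d\|_{16}
 +\bigl\|(\|C_q\|_\op/(Nh))^{1/2}\bigr\|_{16}\le Ch .
\end{equation}
In particular, $\E\hat\mu^2=\E|d|^2\le2$, and
\begin{equation}\label{eq:fresh}
 \|y\cdot d\|_2+\|y\cdot\bar d\|_2\le Ch
 \qquad\text{for every $\cG_q$-measurable $y$ with $|y|\le1$.}
\end{equation}

Let $\se_N$ be the last coordinate vector, and define
\[
 g=(g_{1N},\dots,g_{N-1,N},0),\quad
 z=\frac{X_{p,N}-X_{q,N}}{\sqrt{rh}},\quad
 \sg=g+z\se_N,\quad v=\sqrt t\,\bar d+\sqrt r\,\se_N .
\]
Thus $\sqrt h\,\sg\cdot v$ is the increment of the cavity field
$\sqrt{t/N}\,g\cdot\bar m_a+X_{a,N}$ over the window. Let $\cB$ be
generated by the couplings not incident to $N$, the first $N-1$ coordinates
of $X$ on $[0,p]$, the last coordinate on $[0,q]$, and the bridge of the
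last coordinate on $[q,p]$. We also adjoin to $\cB$, and to every $\cG_a$,
one uniform variable independent of everything else. The vector $v$ is
$\cB$-measurable. Under the reference law, $\sg$ is a standard Gaussian
vector independent of $\cB$.

Finally, define $\chi(a,\mu)=u_{*,xx}(a,x)$, where $x$ solves
$u_{*,x}(a,x)=\mu\in(-1,1)$. Differentiating the scalar equation gives
\[
 \partial_\mu(\chi^2)=2u_{*,xxx},\qquad
 \partial_a(\chi^2)=u_{*,xxx}^2-u_{*,xx}u_{*,xxxx}-2\gamma_*u_{*,xx}^3 .
\]
By Proposition~\ref{prop:scalar}(a) and (d), the function $\chi^2$ and its
Lipschitz constant are at most $C\kappa^{-C}$ on
$[0,1-\kappa]\times(-1,1)$. When no arguments are shown, $\chi$ means
$\chi(p,\mu_q)$.

\begin{lemma}\label{lem:stein}
Let $w\in\R^N$ be $\cB$-measurable.
\begin{enumerate}[label=\textup{(\alph*)}]
\item $\E[(\sg\cdot w)^8\mid\cB]\le C\kappa^{-C}|w|^8$.
\item Suppose that $|w|$ is tame, and that $\|y\cdot w\|_2$ is negligible
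uniformly over $\cG_q$-measurable $y$ with $|y|\le1$ and $y_N=0$. Then, for
$k\in\{1,2\}$ and $\cB$-measurable $f$ with $|f|\le9$,
\[
 \E[f\chi^k(\sg\cdot w)^2]\simeq\E[f\chi^k|w|^2].
\]
These hypotheses hold for $w=v$.
\item $\E[\hat\mu\,\sg\cdot v]\simeq b(p)$.
\end{enumerate}
\end{lemma}

\begin{proof}
In this proof, $\nabla$ is the gradient in $\sg$ with $\cB$ fixed. Put
$\vartheta=\nabla\Lambda_p$. Gaussian integration by parts under the
density \eqref{eq:density} gives
\begin{equation}\label{eq:stein}
 \E[F\,\sg\cdot w\mid\cB]=\E[w\cdot\nabla F+F\,\vartheta\cdot w\mid\cB].
\end{equation}
Let $\mathsf n_a$ be the martingale with coordinates
$\E[\sigma_i\sigma_N\mid\cG_a]$ for $i<N$ and last coordinate zero. For
$a\le p$,
\[
 \nabla U_a=\sqrt{t/N}\,\mathsf n_a+\sqrt{r/h}\,(a-q)_+\,\mu_a\se_N .
\]
This vector has norm at most one. Thus
$|\vartheta|\le2\gamma(p)\le C\kappa^{-2}$ by Lemma~\ref{lem:energy}.
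Taking $F=(\sg\cdot w)^7$ in \eqref{eq:stein} and applying H\"older's
inequality proves (a).

For $i<N$, we have $\mathsf n_{a,i}=\mu_am_{a,i}+(C_a)_{iN}$. Symmetry and
\eqref{eq:grid} give
\begin{equation}\label{eq:factor}
 N^{-1/2}\|\mathsf n_a-\mu_a\bar m_a\|_2\le Ch^{300},\qquad a\in\{q,p\}.
\end{equation}
Hence $\|\mathsf n_p-\mathsf n_q\|_2\le C\sqrt{Nh}$. By the martingale
property, $\|\nabla U_a-\nabla U_q\|_2\le C\sqrt h$ for all $a\in[q,p]$. It
follows that
\[
 \vartheta-\nabla\Lambda_q=\gamma(p)(\nabla U_p-\nabla U_q)
 -\int_{(q,p]}(\nabla U_a-\nabla U_q)\,\nu(\dd a)
\]
is tame and small. The vectors $\nabla\Lambda_q$ and $\nabla\mu_q$ are
$\cG_q$-measurable, have last coordinate zero, and have norm at most
$C\kappa^{-2}$. For $\nabla\mu_q$, this is
Proposition~\ref{prop:known}(e), used with terminal time $1-\kappa/2$.
Under the hypotheses of (b), both $\vartheta\cdot w$ and
$w\cdot\nabla\mu_q$ therefore have negligible $L^2$ norm.

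Taking $F=f\chi^2\,\sg\cdot w$ in \eqref{eq:stein} proves (b) for $k=2$.
For $k=1$, replace $\chi$ by $(\chi^2+\epsilon^2)^{1/2}$, whose Lipschitz
constant in $\mu_q$ is at most $C\kappa^{-C}/\epsilon$. The total error is
at most $C\kappa^{-C}(\epsilon+h^c/\epsilon)$, and we take
$\epsilon=h^{c/2}$. The hypotheses hold for $v$ by \eqref{eq:window} and
\eqref{eq:fresh}.

For (c), take $F=\hat\mu$ and $w=v$. The term containing $\vartheta$ is
negligible. So is $h^{-1/2}\E[v\cdot\nabla\mu_q]$, by \eqref{eq:fresh}.
Since $\mu_p=(rh)^{-1/2}\partial_zU_p$, we have
\[
 v\cdot\nabla\mu_p=(rh)^{-1/2}\partial_z(v\cdot\nabla U_p)
 =(rh)^{-1/2}\partial_z(\mu_pY+Y'),
\]
where
\[
 Y=\sqrt h\,|v|^2+tN^{-1/2}\bar m_q\cdot\bar d,\qquad
 Y'=tN^{-1/2}(\mathsf n_p-\mu_p\bar m_p)\cdot\bar d .
\]
The variable $Y$ is $\cB$-measurable, and $\|Y-\sqrt h\|_2\le Ch$. Also
$(rh)^{-1/2}\partial_z\mu_p=(H_p)_{NN}$, which is at most $C\kappa^{-2}$
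and has mean $b(p)$. Finally, \eqref{eq:stein} with $w=\se_N$ and
\eqref{eq:factor} give
$|\E\partial_zY'|=|\E[Y'(z-\vartheta_N)]|\le C\kappa^{-C}h^{300}$. Thus
$h^{-1/2}\E[v\cdot\nabla\mu_p]\simeq b(p)$.
\end{proof}

\subsection{Increments of one magnetization}
For the window $[q_j,q_{j+1}]$, put
$\tau_j=\|\hat\mu-\chi\,\sg\cdot v\|_2$. The energy bound in
Lemma~\ref{lem:energy} forces these errors to be small on average.

\begin{lemma}\label{lem:tap}
Up to a negligible additive error,
$\sum_{j:\,q_{j+1}\le1-\delta}h\tau_j^2\le C\kappa\delta^{-3/2}$.
\end{lemma}

\begin{proof}
Let $\Phi(a,\mu)=\sup_x\{\mu x-u_*(a,x)\}$. The scalar equation gives
\begin{equation}\label{eq:legendre}
 \partial_a\Phi(a,\mu)=\tfrac12\bigl(\chi(a,\mu)+\gamma_*(a)\mu^2\bigr),
 \qquad-u_*(0,0)\le\Phi\le0 .
\end{equation}
On a given window, let $x$ solve $u_{*,x}(p,x)=\mu_q$, and put
$y=\sqrt h\,\sg\cdot v$. Consider the Fenchel gap
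\[
 \Gamma_j=\Phi(p,\mu_p)+u_*(p,x+y)-\mu_p(x+y).
\]
Since $u_{*,xx}(p,\cdot)\le C/(1-p)$,
\begin{equation}\label{eq:gap}
 \Gamma_j\ge c(1-p)\bigl(\mu_p-u_{*,x}(p,x+y)\bigr)^2\ge0 .
\end{equation}
On the other hand, Taylor's formula gives
\[
 \Gamma_j\le\Phi(p,\mu_p)-\Phi(p,\mu_q)-(x+y)(\mu_p-\mu_q)
 +\tfrac12\chi y^2+C\kappa^{-2}|y|^3 .
\]
The term $x(\mu_p-\mu_q)$ has conditional mean zero given $\cG_q$. By
Lemma~\ref{lem:stein} and \eqref{eq:window},
\[
 h^{-1}\E[y(\mu_p-\mu_q)]\simeq b(p),\qquad
 h^{-1}\E[\chi y^2]\simeq\E\chi,\qquad h^{-1}\E|y|^3\simeq0 .
\]
By \eqref{eq:legendre}, the regularity of $\chi$, and
Lemma~\ref{lem:coarse},
\[
 \frac1h\E\bigl[\Phi(p,\mu_q)-\Phi(q,\mu_q)\bigr]
 \simeq\frac12\E\chi+\frac1{2h}\int_q^pa\gamma_*(a)\dd a .
\]
The terms $\E\chi$ cancel. Summing over the windows, we find that
$\sum_{j<n}\E\Gamma_j$ is at most
\[
 \E\Phi(q_n,\mu_{q_n})+u_*(0,0)-\frac12\int_0^{q_n}a\gamma_*(a)\dd a
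 -\int_0^{q_n}b(a)\dd a
\]
plus a negligible error. By \eqref{eq:legendre}, Lemma~\ref{lem:coarse},
and $\int\gamma_*=1$,
\[
 \E\Phi(q_n,\mu_{q_n})\le-\frac{S(q_n)}2\int_{q_n}^1\gamma_*(a)\dd a
 \le-\frac12\int_{q_n}^1a\gamma_*(a)\dd a+C\kappa .
\]
Now $u_*(0,0)-\frac12\int_0^1a\gamma_*=E(0)\le\int_0^1b+3\lambda$ and
$b\le2\delta^{-1/2}$. Hence
$\sum_{j<n}\E\Gamma_j\le C\kappa\delta^{-1/2}$, up to a negligible error.
The lemma follows from \eqref{eq:gap} and
$|u_{*,x}(p,x+y)-\mu_q-\chi y|\le C\kappa^{-2}y^2$.
\end{proof}

\subsection{Linear prediction from the noise}
On the window $[q,p]=[q_j,q_{j+1}]$, define
\[
 \sw=\frac{B_p-B_q}{\sqrt h},\qquad
 A=\sqrt{\frac rN}\,\frac1h\,\E\Bigl[\int_q^pH_a\dd a\Bigm|\cG_q\Bigr],
 \qquad\rho_j=\E|d-A\sw|^2 .
\]
By It\^o's isometry, each coordinate of $A\sw$ is the best $L^2$
approximation of the same coordinate of $d$ by a linear form in $\sw$ with
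$\cG_q$-measurable coefficients. Moreover,
\begin{equation}\label{eq:rho}
 \rho_j=\frac1h\E\int_q^p\Bigl\|\sqrt{\frac rN}H_a-A\Bigr\|_\Fr^2\dd a\le2,
 \qquad A^2+\Cov(d-A\sw\mid\cG_q)=\E[dd^T\mid\cG_q].
\end{equation}
By \eqref{eq:window}, $\|A\|_\Fr$ is tame, while $\|A\|_\op$ and
$(\|A\|_\Fr-1)_+$ are small.

Let $\mathcal K=r\int_q^p\gamma(a)^2|m_a-\bar m_a|^2\dd a$. Call the window
\emph{good} if $\E\mathcal K\le\sqrt h$. By Lemma~\ref{lem:energy}, the sum
of $\E\mathcal K$ over all windows is at most $C\kappa^{-C}$. The windows
that are not good therefore have negligible total length.

\begin{lemma}\label{lem:contract}
On a good window, $\rho_j\le Cr^{-2}\tau_j^2$ up to a negligible additive
error.
\end{lemma}

\begin{proof}
\emph{Step 1: A $\cB$-measurable version of the residual.}
Let $\bar\cG_q$ be generated by the couplings not incident to $N$ and the
first $N-1$ coordinates of $X$ on $[0,q]$. From $\bar\cG_q$ and the
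auxiliary uniform variable, construct a matrix $A'$ that has the same
conditional law as $A$ given $\bar\cG_q$. Let $\Pi$ be the projection onto
the first $N-1$ coordinates, and let $\mathsf T$ be the radial projection
onto the ball of radius $3$. Put
\[
 \bar\sw=\frac1{\sqrt{rh}}
 \Bigl(\Pi(X_p-X_q)-r\int_q^p\gamma(a)\bar m_a\dd a\Bigr),\qquad
 w(A')=\mathsf T(\bar d-\Pi A'\bar\sw),
\]
and define $w(A)$ in the same way. The vector $w=w(A')$ is
$\cB$-measurable.

We have $|\bar\sw-\Pi\sw|^2\le\mathcal K$. Since $\|A'\|_\op$ is small, the
difference between $\bar d-\Pi A'\bar\sw$ and $d-A'\sw$ is small. Given
$\cG_q$, the variable $|A'\sw|^2$ has mean $\|A'\|_\Fr^2$ and variance at
most $2\|A'\|_\op^2\|A'\|_\Fr^2$. Thus $(|d-A'\sw|-2)_+$ is small, and the
truncation $\mathsf T$ is active with negligible probability. The same
statements hold for $A$. Consequently,
\begin{equation}\label{eq:versions}
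 \|w(A')-(d-A'\sw)\|_2\simeq0,\qquad\|w(A)-(d-A\sw)\|_2\simeq0 .
\end{equation}

Consider a second law, which agrees with ours on $\cG_q$ and under which
$X$ has drift $r\gamma\bar m$ on the window. By Girsanov's theorem, the
relative entropy of our law with respect to it is $\E\mathcal K/2$. By
Pinsker's inequality, the two laws are at negligible total variation
distance. Under the second law, $(\bar d,\bar\sw)$ is conditionally
independent of $\cG_q$ given $\bar\cG_q$, so $w(A')$ and $w(A)$ have the
same distribution. Both are bounded, and hence
$\E|w(A')|^2\simeq\E|w(A)|^2$ under our law. Since
$\E|d-A'\sw|^2=\rho_j+\E\|A-A'\|_\Fr^2$, we deduce from
\eqref{eq:versions} that $\E\|A-A'\|_\Fr^2\simeq0$. Therefore
\begin{equation}\label{eq:w}
 \|w-(d-A\sw)\|_2\simeq0 .
\end{equation}
By \eqref{eq:w}, \eqref{eq:rho}, and \eqref{eq:fresh}, the vector $w$
satisfies the hypotheses of Lemma~\ref{lem:stein}(b).

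\medskip
\emph{Step 2: A linear predictor for the last coordinate.}
By symmetry, $\sqrt{\rho_j}$ is the $L^2$ distance from
$\hat\mu=\sqrt Nd_N$ to the linear forms in $\sw$ with $\cG_q$-measurable
coefficients. One such form is
\[
 Y=\chi\bigl(\sqrt t\,g\cdot A'\Pi\sw+\sqrt r\,\sw_N\bigr).
\]
Lemma~\ref{lem:stein}(a), applied to the rows of $A'\Pi$, and Minkowski's
inequality show that $|A'g|$ is tame. Hence $Y$ is tame and
$g\cdot A'(\bar\sw-\Pi\sw)$ is small. Also $|z-\sw_N|\le\gamma(p)\sqrt h$.
It follows that $\chi\,\sg\cdot v-Y-\sqrt t\,\chi\,\sg\cdot w$ is tame and
small. Up to a negligible error, we obtain
\begin{equation}\label{eq:contract}
 \sqrt{\rho_j}\le\|\hat\mu-Y\|_2\le\tau_j+\sqrt t\,\|\chi\,\sg\cdot w\|_2 .
\end{equation}

\medskip
\emph{Step 3: Closing the inequality.}
Let $f=\min\{3,|d-A\sw|\}$. Apply Lemma~\ref{lem:stein}(b) first to $w$,
and then to $v$ with the weight $|w|^2$. With \eqref{eq:window} and
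\eqref{eq:w}, this gives
\[
 \E[\chi^2(\sg\cdot w)^2]\simeq\E[\chi^2|w|^2]
 \simeq\E[|w|^2\chi^2(\sg\cdot v)^2]\simeq\E[f^2\chi^2(\sg\cdot v)^2].
\]
The square root of the last expression is at most
$\|f\hat\mu\|_2+3\tau_j$. The variable $f$ is invariant under permutations
of the sites, so
\[
 \E[f^2\hat\mu^2]=\E[f^2|d|^2]\le\rho_j+Ch .
\]
Substitution in \eqref{eq:contract} gives
$(1-\sqrt t)\sqrt{\rho_j}\le4\tau_j$ up to a negligible error. Since
$1-\sqrt t\ge r/2\ge\kappa/2$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:hessian}]
Combine Lemmas~\ref{lem:tap} and~\ref{lem:contract}, and use $\rho_j\le2$
on the windows that are not good. This gives
\[
 \sum_{j:\,q_{j+1}\le1-\delta}h\rho_j
 \le C\kappa\delta^{-7/2}+C\kappa^{-C}h^c .
\]
Recall that $\kappa=\delta^6$ and that $c,C$ do not depend on $\alpha$. We
now fix $\alpha>0$ so small that $h\le\kappa/2$ and the right side is at
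most $C\delta^2$.

By \eqref{eq:rho} and \eqref{eq:window},
$\E\bigl|\|A\|_\Fr^2-1\bigr|\le\rho_j+Ch$ and $\E\|A\|_\op^2\le Ch$. The
first identity in \eqref{eq:rho} and Cauchy--Schwarz then bound the
contribution of one window to \eqref{eq:hessian} by
$Ch(\sqrt{\rho_j}+h)$. The sum of these bounds is at most $C\delta$. The
two remaining end intervals have length at most $h$. They contribute
$O(h)$, by $S'=\frac rN\E\|H\|_\Fr^2$ and Lemma~\ref{lem:coarse}.
\end{proof}

\section{Ground-state bias, variance, and tails}\label{sec:ground}

We now insert Proposition~\ref{prop:hessian} into the interval estimates
and integrate over $r$. The moment inequalities of \cite{AL} then convert
the improved comparison into Theorems~\ref{thm:ground}
and~\ref{thm:tail}. Recall that $\beta=N$, and write
$e(\lambda)=E(\lambda)-\psi_N(\lambda)\ge0$. By
\cite[Proposition~7.7]{AL}, for $N^{-1/7}\le\lambda\le\lambda_0$,
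\begin{equation}\label{eq:old}
 e(\lambda)\le C\Bigl(N^{-2/3}+N^{-3/4}\lambda^{-1/2}+\frac L{N\lambda}\Bigr)
 \le CN^{-2/3}.
\end{equation}

\begin{proposition}\label{prop:comparison}
There is an absolute constant $\eta\in(0,1/70)$ such that
$e(\lambda)\le CN^{-2/3-\eta}$ for all $\lambda$ in the range
\eqref{eq:range}.
\end{proposition}

\begin{proof}
By Proposition~\ref{prop:known}(d), $4e(\lambda)=\int_0^1\cD_N(r)\dd r$,
and the range $r\le1/N$ contributes $O(1/N)$. Let $\delta=N^{-\alpha}$ be
as in Proposition~\ref{prop:hessian}, and put $K=\delta^{-1/15}$. For each
$r>1/N$, fix a minimizer and divide the levels in $\cD_N(r)$ as follows.

\medskip
\emph{Step 1: The region $r\ge1/K$, $1/K\le x\le K$, $Q(x)\le1-\delta$.}
Let $\mathcal E(a,p)$ be the integral in \eqref{eq:hessian} taken over
$[a,p]$. If $a<p$ lie in $\supp\nu$, then $S(p)-S(a)=p-a$. Hence
$\mathcal E(a,p)\le3(p-a)$, and Doob's inequality gives
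$\E\sup_{a\le q\le p}D_{a,q}\le4(p-a)$. By It\^o's formula,
\[
 D_{a,p}-(p-a)=\int_a^p\Bigl(\frac rN\|H_q\|_\Fr^2-1\Bigr)\dd q
 +\frac{2\sqrt r}N\int_a^p(m_q-m_a)^TH_q\dd B_q .
\]
The last term has quadratic variation at most
$4\sup_qD_{a,q}\int_a^p\frac rN\|H_q\|_\op^2\dd q$. The
Burkholder--Davis--Gundy and Cauchy--Schwarz inequalities give
\[
 \E|D_{a,p}-(p-a)|\le C\sqrt{(p-a)\,\mathcal E(a,p)} .
\]

Let $s=K^3M^{-1/3}\le1/K$. The levels in this region form an interval.
Divide it into at most $CK/s$ intervals $J$ with $|J|\le s$ and
$\ell(J)\le s$. Let $\mathcal E_J$ be the integral in \eqref{eq:hessian}
over the convex hull of $Q(J)$. These hulls have disjoint interiors, so
$\sum_J\mathcal E_J\le C\delta$. By \eqref{eq:cellgain} with $u=1/K$, the
contribution of the region to $\cD_N(r)$ is at most
\[
 \frac{CL^2K^2}{Ms}+Cs^2\sum_J\sqrt{s\,\mathcal E_J}
 \le\frac{CL^2K^2}{Ms}+Cs^2\sqrt{K\delta}\le CL^2K^{-1}M^{-2/3}.
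\]
Its integral in $r$ is at most $CL^2K^{-1}N^{-2/3}$.

\medskip
\emph{Step 2: Large levels and overlaps near one.}
In all remaining regions we apply \eqref{eq:shell} on dyadic levels. The
terms $L^2/(Mu)$ contribute at most $CL^3/(N\lambda)\le CL^3N^{-6/7}$ in
total. For the other terms, use $\ell\le1$ when $x>K$. Use $\ell\le\delta$
when $x\ge1/K$ and $Q(x)>1-\delta$. These two regions contribute at most
\[
 CL^2N^{-2/3}\bigl(K^{-1/3}+K^{1/3}\delta^{2/3}\bigr)
 \le CL^2K^{-1/3}N^{-2/3}.
\]

\medskip
\emph{Step 3: The region where $x<1/K$ or $r<1/K$.}
Here we use the quantile localization of \cite[Lemma~7.6]{AL}, in the form
obtained in Steps~2--4 of the proof of \cite[Proposition~7.7]{AL}. Put
\[
 \varepsilon=e(\lambda)+C\lambda^5,\qquad
 a_u(r)=\min\bigl\{1,\ r^{-7/11}\varepsilon^{2/11}
 +r^{-5/8}u^{3/8}\varepsilon^{1/8}\bigr\}.
\]
It is shown there that $\ell([u,2u))\le C(u+a_u(r))$ for dyadic $u\le1$,
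and that
\[
 \sum_{u\le1}u^{-1/3}\int_0^1r^{-2/3}a_u(r)^{2/3}\dd r
 \le C\bigl(\lambda^{-1/3}\varepsilon^{2/21}
 +\lambda^{-2/15}\varepsilon^{1/15}\bigr).
\]
By \eqref{eq:old} and \eqref{eq:range}, the right side is at most
\[
 C\bigl(N^{1/21-4/63}+\lambda^{1/7}+N^{2/105-2/45}+\lambda^{1/5}\bigr)
 \le CN^{-1/70}.
\]
For $u>1$ we use $\ell\le1$. What remains of \eqref{eq:shell} is then
$CL^2(Nr)^{-2/3}\min\{u^{1/3},u^{-1/3}\}$. Summed and integrated over the
region where $u<1/K$ or $r<1/K$, it is at most $CL^2K^{-1/3}N^{-2/3}$.

Altogether,
$e(\lambda)\le CL^3N^{-2/3}(N^{-\alpha/45}+N^{-1/70})$. Any positive
$\eta<\alpha/45$ has the required property.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:ground} and~\ref{thm:tail}]
Expectations now refer to the Gaussian couplings. Let
$Y=F_{N,\beta}/\beta$. For every $n$, we have
$0\le F_{n,\beta}/\beta-G_n\le n(\log2)/\beta$. Taking $n=N$, and also
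letting $n\to\infty$, gives
\begin{equation}\label{eq:soft}
 0\le Y-G_N\le\log2,\qquad0\le N(E(0)-e_*)\le\log2 .
\end{equation}
Put $\tau=2/15+\eta/5$, so that $1/10<\tau<1/7$.

\medskip
\emph{Step 1: The upper bounds.}
Apply \eqref{eq:untilt} and Proposition~\ref{prop:comparison} at
$\lambda=N^{-\tau}$. With \eqref{eq:soft}, they give
$e_*-\E G_N/N\le CN^{-2/3-\eta}$. The variance upper bound follows from the
inequality
\begin{equation}\label{eq:varmean}
 e_*-\frac{\E G_N}N\ge c\Bigl(\frac{\Var G_N}N\Bigr)^{5/4}
\end{equation}
of \cite[Lemma~7.4]{AL}.

\medskip
\emph{Step 2: The lower bounds.}
Let $A_0$ be a large constant and $A_0N^{-\tau}\le\lambda\le\lambda_0$.
Use Proposition~\ref{prop:comparison} if $\lambda\le N^{-1/10}$, and
\eqref{eq:old} otherwise. In both cases, $e(\lambda)$ is at most half of
the lower bound in Proposition~\ref{prop:scalar}(c). Hence
\begin{equation}\label{eq:sixth}
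 \log\E e^{\lambda(Y-NE(0))}
 =N\lambda\bigl(E(\lambda)-E(0)-e(\lambda)\bigr)-\frac{\lambda^2}4
 \ge cN\lambda^6 .
\end{equation}
By \cite[Proposition~5.1]{AL}, there is an absolute $c'>0$ such that
$\log\E e^{\lambda(Y-\E Y)}\le1$ whenever
$\lambda^2(\Var Y+\beta^{-2})\le c'$. At $\lambda=A_0N^{-\tau}$, the right
side of \eqref{eq:sixth} tends to infinity, and $\E Y\le NE(0)$. Thus
$\Var Y\ge cN^{2\tau}$. By \eqref{eq:soft},
$\Var G_N\ge cN^{4/15+2\eta/5}$. Substitution in \eqref{eq:varmean} gives
the lower bound on the bias and completes the proof of
Theorem~\ref{thm:ground}.

\medskip
\emph{Step 3: The tails.}
Let $\mathcal L(\lambda)=\log\E e^{\lambda(G_N-Ne_*)}$. By
\eqref{eq:soft} and \eqref{eq:sixth}, $\mathcal L(\lambda)\ge cN\lambda^6$
for $A_0N^{-\tau}\le\lambda\le\lambda_0$. After decreasing $\lambda_0$ if
necessary, \cite[Lemma~7.9]{AL} gives
$\mathcal L(\lambda)\le CN\lambda^6$ for all $0<\lambda\le\lambda_0$.
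Moreover, $\mathcal L(\lambda)/\lambda$ is convex by
\cite[Lemma~5.2]{AL}. Under these three conditions and $\tau<1/6$,
\cite[Proposition~6.1]{AL} gives the two-sided tail bound with exponent
$6/5$ for $AN^{-5\tau}\le x\le x_*$. Since $5\tau=2/3+\eta$, this is
Theorem~\ref{thm:tail}.
\end{proof}

\end{document}
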